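# Birational maps of small entropy: structure, a Lehmer gap, and linearization in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complex birational map of zero algebraic entropy is a tower of fibrewise pseudo-automorphisms of projective varieties. The proof also shows that the dynamical degrees of rational self-maps of $\mathbb P^d$ omit an interval $(1,1+\eta_d)$. We deduce that an unbounded degree sequence grows at least linearly, and that every birational map of $\mathbb P^d$ with subquadratic degree growth is a cascade of linear difference equations.

## 1. Introduction

Let $f$ be a dominant rational self-map of a complex projective variety $X$ of dimension $d$, and let $H$ be ample. Put
$$\deg f^n=(f^n)^*H\cdot H^{d-1},\qquad \lambda(f)=\lim_n(\deg f^n)^{1/n}.$$
The number $\log\lambda(f)$ is the algebraic entropy [BV].

Kamiya, Kanki, Mase and Tokihiro [KKMT] construct a lattice equation, and prove separately that it is linearizable and that its degrees grow linearly. They ask for a classification of linearizable systems like the one known for second-order maps. Two general questions lie behind this. What does a map of zero entropy look like? Does linear degree growth force linearizability, as is conjectured in the subject (see [KQZ, §6])? We answer both for maps of any dimension, which includes finite-dimensional reductions of lattice equations.

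### Previous results

For surfaces the answers are due to Gizatullin [Gi] and Diller–Favre [DF]. A birational map with $\lambda=1$ is conjugate to an automorphism or preserves a ruling, and its degrees are bounded, linear or quadratic. Moreover, no birational surface map has dynamical degree strictly between $1$ and Lehmer's number (McMullen [Mc], Blanc–Cantat [BC]).

These proofs use models on which degrees obey a linear recursion. In higher dimension such models need not exist, and $\lambda$ can be transcendental [BDJK]. The general results I know of are the following.

- Hu [Hu] recently proved a polynomial upper bound for $\deg f^n/\lambda(f)^n$. This excludes intermediate growth.
- Cantat and Xie [CX] proved that unbounded degrees cannot grow arbitrarily slowly. Urech [Ur] gave lower bounds for polynomial maps. These bounds are sublinear.
- Xie [Xi] proved lower semicontinuity of $\lambda$ in families. This gives a gap above $1$, but one that depends on $\deg f$.

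### New results

A *pseudo-automorphism* is a birational self-map that is an isomorphism in codimension one. A variety on which a map acts in this way is a "space of initial conditions" for it. We abbreviate "rationally connected" to RC.

**Theorem A (structure).** *Let $f$ be birational with $\lambda(f)=1$. There is a tower of $f$-equivariant dominant rational maps with irreducible general fibres,*
$$X=X_r\dashrightarrow X_{r-1}\dashrightarrow\dots\dashrightarrow X_0=\mathrm{point},$$
*with the following properties.*

1. *The generic fibre of $X_i\dashrightarrow X_{i-1}$ has a normal projective model $Z_i$ on which $f$ acts as a pseudo-automorphism, semilinear over $\mathbb C(X_{i-1})$.*
2. *The degrees of the iterates on $Z_i$ are $\asymp n^{2e_i}$ for an integer $e_i\ge0$.*
3. *Every $Z_i$ is RC, except that $Z_1$ may instead be non-uniruled.*

Hence a zero-entropy map preserves a nontrivial fibration unless it is conjugate to a pseudo-automorphism of a projective variety, with degrees $\asymp n^{2e}$. This answers [Ur, Question 4] outside that case.

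**Theorem B (gap).** *For every $X$ there is $\eta>0$ such that every dominant rational self-map of $X$ has $\lambda=1$ or $\lambda\ge1+\eta$. If $X$ is RC, then $\eta$ depends only on $d$.*

**Theorem C (slow growth).**

1. *Either $\deg f^n$ is bounded, or $\deg f^n\ge cn$ for some $c>0$ and all $n\geq1$.*
2. *Suppose that $X$ is RC and $\liminf\deg f^n/n^2=0$. Then each step of the tower is linear. That is, there are points $u_i\in\mathbb P^{N_i}(\mathbb C(X_i))$ such that*
$$\mathbb C(X_i)=\mathbb C(X_{i-1})(u_i),\qquad u_i\circ f=\mathsf M_i\,u_i,\qquad \mathsf M_i\in \mathrm{PGL}_{N_i+1}(\mathbb C(X_{i-1})).$$

Part 1 is sharp, as $(x,y)\mapsto(x,xy)$ shows. Part 2 says that the recurrence is solved by a succession of linear systems, the coefficients of each being rational in the solutions of the earlier ones. This is the higher-dimensional form of the projective and Gambier types.

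The constant $\eta$ is not made explicit. We do not prove that the total degree is always comparable to an integer power of $n$, and we do not treat unreduced lattice equations.

### The method

For a finite group one averages a polarization and runs an equivariant minimal model program, as in [PS]. If $\lambda(f)$ is close to $1$, the divisor $D=\sum q^{|i|}(f^i)^*H$, with $q$ close to $1$, is *almost* invariant.

For $t$ just above the pseudo-effective threshold, we attach to $K+tD$ a subfield of $\mathbb C(X)$ and a set of divisorial valuations. Both increase with $t$, and $f^{\pm1}$ maps the objects at $t$ into those at $t/q$. We show that one of the two chains is nontrivial and has bounded length. It therefore pauses, and at the pause it is exactly invariant.

The main technical step is Proposition 4.1, an approximate form of the boundedness of RC Calabi–Yau pairs [BDS, B3]. It rests on Birkar's theorems, and its induction over Fano type fibrations follows the pattern of those papers.

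## 2. Conventions and quoted results

### Fields and divisors

A ground field $k$ is a finitely generated extension of $\mathbb C$, or the algebraic closure of one. Thus $\bar k\cong\mathbb C$, and theorems over $\mathbb C$ apply with the same constants.

A *function field* $F/k$ is finitely generated, with $k$ algebraically closed in $F$. An intermediate field is *closed* if it is algebraically closed in $F$. A *model* is a normal projective variety with function field $F$. Geometric properties are read over $\bar k$.

All divisors have rational coefficients. A $\mathbb Q$-Cartier divisor on a model of $F$, or of a subfield, is identified with its pullbacks. A prime divisor $E$ is identified with its valuation. For a subfield $L$, either $\operatorname{ord}_E$ is trivial on $L$, and $E$ is *horizontal*, or $\operatorname{ord}_E|_L=m_E\operatorname{ord}_\Gamma$ for a prime divisor $\Gamma$ on some model of $L$. In the second case $E$ *lies over* $\Gamma$. We write psef for pseudo-effective.

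A *twisted automorphism* of $F/k$ is a field automorphism $\sigma$ of $F$ with $\sigma(k)=k$ (compare [AX]). It transports models and divisors, and preserves canonical classes and intersection numbers. A model is *$\sigma$-stable* if $\sigma$ permutes its prime divisors. This means that $\sigma$ acts on it as a semilinear pseudo-automorphism.

### Degrees

Fix a nef and big $H$ on a model of $F/k$, of dimension $d$. Put
$$\deg\sigma^n=\sigma^nH\cdot H^{d-1},\qquad \lambda(F/k)=\lim_n(\deg\sigma^n)^{1/n}.$$
For $u\in\mathbb P^N(F)$, put $h(u)=u^*\mathcal O(1)\cdot H^{d-1}$. The following facts are standard consequences of the Siu and Khovanskii–Teissier inequalities; see [Da].

- **(D1)** There is $C$ such that $C(N\cdot H^{d-1})H-N$ is psef for every nef $N$. Up to bounded factors, $\deg$ and $h$ do not depend on $H$. Also $\deg\sigma^{n+1}\asymp\deg\sigma^n$ and $\deg\sigma^{-n}\lesssim(\deg\sigma^n)^{d}$.
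- **(D2)** If $F=k(u)$, then $\deg\sigma^n\asymp h(\sigma^nu)$.
- **(D3)** For a closed subfield $L$, we have $h_{F/L}\lesssim h_{F/k}$, and $h_{F/k}\asymp h_{L/k}$ on points defined over $L$. So if $\sigma L=L$, the degrees on $F/L$ and on $L/k$ are at most a constant times those on $F/k$.

We also use the product formula [DN]: $\lambda(F/\mathbb C)=\max\{\lambda(F/L),\lambda(L/\mathbb C)\}$.

From here to the end of Section 4, $k$ is algebraically closed.

### Generalized pairs

A *generalized pair* $(X,\Delta+M)$ consists of $\Delta\ge0$ on $X$ and a nef divisor $M$ on a higher model, such that $K_X+\Delta+M_X$ is $\mathbb Q$-Cartier. Here $M_X$ is the pushforward of $M$. Its log discrepancies $a(E)$ are defined on high models $Y$ by
$$K_X+\Delta+M_X=K_Y+\sum(1-a(E))E+M.$$
It is *$\epsilon$-lc* if all $a(E)\ge\epsilon$. We always take $\epsilon\le\frac12$.

If $M$ is semiample, we can replace it on a log resolution by a general $\mathbb Q$-linearly equivalent effective divisor with small coefficients. We call this *passing to an ordinary pair*. It preserves the class of $K_X+\Delta+M_X$ and the $\epsilon$-lc property, and it increases no log discrepancy. The same can be done with a semiample summand of $M$ whose complement is nef.

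### Quoted theorems

**(Q1)** [BCHM]. Let $(Y,\Delta)$ be $\mathbb Q$-factorial and klt, projective over a base, with $\Delta$ big over the base. If $K_Y+\Delta$ is relatively psef, it has a $\mathbb Q$-factorial minimal model on which it is relatively semiample. If moreover $K_Y$ is not relatively psef, then the least $s$ with $K_Y+s\Delta$ relatively psef is rational, and some $K_Y$-MMP over the base ends with a Mori fibre space. Finally, any finite set of exceptional divisors of log discrepancy at most $1$ over a klt pair can be extracted, with no others, on a $\mathbb Q$-factorial model.

**(Q2)** [B1]. The $\epsilon$-lc Fano varieties of a given dimension form a bounded family.

A *Fano type fibration* is a klt pair $(W,\Lambda)$ with a projective contraction $W\to V$, possibly birational, such that $-K_W$ is big over $V$ and $K_W+\Lambda\sim_{\mathbb Q}Q$ for a divisor $Q$ on $V$.

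**(Q3)** [B2, Theorems 1.2–1.4]. Suppose in addition that $(W,\Lambda)$ is projective and $\epsilon$-lc of dimension $n$. Suppose that $A_V$ is very ample on $V$, with $A_V^{\dim V}\le r$ and $A_V-Q$ ample. Then, with bounds depending only on $n,r,\epsilon$:

- $W$ lies in a bounded family, so its Picard number is bounded.
- $W$ has a very ample $A_0$ with $A_0^n$ and $A_V\cdot A_0^{n-1}$ bounded.
- If $W$ is $\mathbb Q$-factorial, then $(W,(1+2c)\Lambda)$ is klt for a constant $c\in(0,1)$.

For the second item, apply [B2, Theorem 1.3] after adding to $\Lambda$ half the pullback of a general member of $|A_V|$.

**(Q4)** [B3, Theorem 1.1]. There is $\epsilon_1=\epsilon_1(d,\epsilon)>0$ with the following property. For any $\epsilon$-lc Fano type fibration of dimension at most $d$, and any prime divisor $\Gamma$ on its quasi-projective base, the log canonical threshold of the pullback of $\Gamma$ over the generic point of $\Gamma$ is at least $\epsilon_1$.

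**(Q5)** [Fi, Theorem 1.4]. Let $(X,\Delta+M)$ be a projective generalized klt pair, and let $X\to B$ be a contraction with $K_X+\Delta+M_X\sim_{\mathbb Q}P$ for a divisor $P$ on $B$. Put
$$\tau(\Gamma)=\min\{a(E)/m_E: E\text{ lies over }\Gamma\}.$$
There is a nef $M'$ on a model of $k(B)$ such that, on every sufficiently high model $B'$,
$$P=K_{B'}+\sum(1-\tau(\Gamma))\Gamma+M'.$$

**(Q6)** [BP, PT]. Let $Y\to T$ be a contraction of smooth projective varieties, and let $(Y,\Lambda)$ be klt. If $K_Y+\Lambda$ is $\mathbb Q$-effective on the general fibre, then $K_Y+\Lambda-K_T$ is psef.

### Ample models

Let $D$ be semiample and big on a smooth model $Y$, with $K_Y+D$ big. By (Q1),
$$Z(D)=\operatorname{Proj}\bigoplus_mH^0\big(Y,\lfloor m(K_Y+D)\rfloor\big)$$
is a model that carries a klt pair. It does not depend on $Y$. Let $S(D)$ be its set of prime divisors. These all lie on $Y$, and they are the divisors not contained in the augmented base locus:
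$$E\in S(D)\iff K_Y+D\sim_{\mathbb Q}\text{ample}+\text{an effective divisor not containing }E.\tag{2.1}$$
In particular, $S(D)\subset S(D')$ whenever $D'-D$ is nef.

## 3. Negative curves

A *moving curve* $\gamma$ of $F$ is a family of smooth connected projective curves over an irreducible base, with a dominant rational map from the total space to a model of $F$. We identify $\gamma$ with its general member. The number $D\cdot\gamma$ is defined for every $\mathbb Q$-Cartier $D$ on any model, and it is nonnegative if $D$ is psef. The curve $\gamma$ induces a moving curve, possibly constant, of each subfield.

For a set $\mathcal C$ of moving curves, let $\operatorname{Const}(\mathcal C)$ be the field of functions that are constant along each of them. It is a closed subfield. Chains of closed subfields have length at most $d$, so $\operatorname{Const}(\mathcal C)$ is already attained by a finite subset of $\mathcal C$.

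A model is *adapted* to $\gamma$ if each closed subset of codimension at least $2$ is missed by the general member. Adapted models exist: after flattening the evaluation map, the preimage of such a subset has codimension at least $2$ in the total space, so it cannot dominate the parameter space. A model dominating an adapted model is adapted. The number $K_Y\cdot\gamma$ is the same for all smooth adapted $Y$, and we denote it by $K\cdot\gamma$.

**Definition.** A moving curve $\gamma$ is *negative* if $K_T\cdot\gamma\le-1$ for every smooth model $T$ of every closed subfield on which $\gamma$ is nonconstant.

A negative curve induces a negative curve of every closed subfield.

If $F$ is RC of positive dimension and $D$ is semiample and big on a smooth model $Y$, let $\theta(D)>0$ be the least $t$ for which $K_Y+tD$ is psef. It does not depend on $Y$.

**Lemma 3.1.** *There is a constant $C_d$ such that, for any such $F$ of dimension $d$ and any such $D$, some nonconstant negative curve satisfies*
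$$(K+\theta(D)D)\cdot\gamma=0,\qquad -K\cdot\gamma\le C_d.$$

*Proof.* Write $\theta=\theta(D)$, and choose $\Delta\sim_{\mathbb Q}\theta D$ with $(Y,\Delta)$ $\frac12$-lc. On a minimal model, $K+\Delta$ is semiample and not big. It defines a contraction with positive-dimensional fibres, on which $-K$ is big. Run a $K$-MMP over the base of this contraction. Its steps are $(K+\Delta)$-trivial. We obtain a birational contraction $Y\dashrightarrow Z$ and a Mori fibre space $Z\to B$, with $(Z,\Delta_Z)$ $\frac12$-lc and $K_Z+\Delta_Z$ trivial over $B$.

By (Q2), the general fibre $\Phi$ has bounded anticanonical volume, and $-mK_\Phi$ is very ample for a bounded $m$. Let $\gamma$ be the family of complete intersection curves of $|-mK_\Phi|$, as $\Phi$ varies. Then $Z$ is adapted to $\gamma$, and $-K_Z\cdot\gamma$ is bounded. The map $Y\dashrightarrow Z$ is an isomorphism over the complement of a subset of codimension at least $2$ in $Z$. So $Y$ is adapted too, and both numerical assertions hold.

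Negativity follows by an argument in the spirit of [Zh]. Let $T$ be a smooth model of a closed subfield on which $\gamma$ is nonconstant, and let $A_T$ be ample on $T$. Replace $Y$ by a higher model that maps to $T$. Since $D$ is nef and big, we can write $\theta D\sim_{\mathbb Q}\Lambda+\beta A_T$ with $\beta>0$ and $(Y,\Lambda)$ klt. As $K_Y+\theta D$ is $\mathbb Q$-effective, (Q6) shows that
$$K_Y+\theta D-\beta A_T-K_T$$
is psef. Intersecting with $\gamma$ gives $K_T\cdot\gamma\le-\beta A_T\cdot\gamma<0$. The left side is an integer. ∎

**Lemma 3.2.** *If $\mathcal C$ consists of negative curves and $L=\operatorname{Const}(\mathcal C)$, then $F/L$ is RC.*

*Proof.* Let $T$ be a smooth model of the base of the relative maximal RC fibration of $F/L$, mapping to a model of $L$. Its very general fibres over that model are not uniruled [GHS], so $K_T$ is psef on them [BDPP]. Each $\gamma\in\mathcal C$ lies in these fibres and covers them, so $K_T\cdot\gamma\ge0$. By negativity, $\gamma$ is constant on $k(T)$. Hence $k(T)=L$. ∎

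## 4. A boundedness theorem

**Proposition 4.1.** *Given $d$ and a rational $\epsilon>0$, there are $\delta,\epsilon',r>0$ with the following property.*

*Let $(Y,\Delta)$ be projective and log smooth of dimension at most $d$, with coefficients in $[0,1-\epsilon]$, and let $M$ be nef on $Y$. Let $\mathcal C$ be a finite set of negative curves to which $Y$ is adapted. Assume that*
$$K_Y+\Delta+M\ \text{is psef},\qquad \operatorname{Const}(\mathcal C)=k,\qquad (K_Y+\Delta+M)\cdot\gamma<\delta\quad(\gamma\in\mathcal C).$$
*Put $b(E)=\operatorname{mult}_E\Delta$ if $E$ is on $Y$, and $b(E)=1-\epsilon$ otherwise.*

*Then there are a $\mathbb Q$-factorial model $W$ of $k(Y)$, an $\epsilon'$-lc generalized pair $(W,\Theta+M)$, and a very ample $A$ on $W$ such that:*

- *$\operatorname{mult}_E\Theta\ge b(E)$ for every prime divisor $E$ on $W$;*
- *$A^{\dim W}\le r$, and $A-(K_W+\Theta+M_W)$ is ample.*

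*Proof.* We use induction on $d$. The case of a point is trivial, so assume $\dim Y>0$.

We may assume that $M$ is ample. Indeed, adding a small ample divisor to $M$ preserves the hypotheses, and at the end this summand can be moved into $\Theta$ by taking a general member.

**Step 1. A fibration.** Let $s\le1$ be the least number such that $K_Y+s(\Delta+M)$ is psef. For a nonconstant $\gamma\in\mathcal C$,
$$0\le s(K_Y+\Delta+M)\cdot\gamma+(1-s)K_Y\cdot\gamma\le s\delta-(1-s).$$
Hence $s>0$ and
$$1/s\le1+\delta.\tag{4.1}$$

By (Q1), $s$ is rational, and there are a minimal model $(X,s\Delta_X+sM)$ and a contraction $X\to B$ with
$$K_X+s\Delta_X+sM_X\sim_{\mathbb Q}P,\qquad P\text{ ample on }B.$$
By the minimality of $s$ this divisor is not big, so $\dim B<\dim Y$.

Let $a(E)$ be the log discrepancies of this minimal model. They are at least $\epsilon$. Define
$$\nu(E)=a(E)-1+s\,b(E).$$
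On a common resolution,
$$K_Y+s(\Delta+M)\sim_{\mathbb Q}P+N,\qquad N\ge0,\tag{4.2}$$
where $\operatorname{ord}_EN=\nu(E)$ for every $E$ on $Y$. Thus $\nu(E)\ge0$ for $E$ on $Y$, and $\nu(E)=0$ for $E$ on $X$.

If $B$ is a point, put $W=X$, $V=B$, $\Theta=s\Delta_X$ and $\xi=\epsilon$, and go to Step 5.

**Step 2. Changing the model of the base.** Let $V$ be an open subset of a model of $k(B)$. Let $G$ be a $\mathbb Q$-Cartier divisor on some model of $k(B)$ such that, over $V$, the sum $P+G$ is the pullback of a $\mathbb Q$-Cartier divisor on $V$. Call $E$ *admissible* if $\nu(E)\le\operatorname{ord}_EG$.

*Claim. Suppose that, for some $\xi\in(0,\frac12]$:*

*(i) $a(E)-\operatorname{ord}_EG\ge\xi$ for every $E$ whose centre on the base meets $V$;*

*(ii) an admissible divisor lies over every prime divisor of $V$.*

*Then there are a $\mathbb Q$-factorial $W$ birational to $X$, a contraction $W\to V$, and a generalized pair $(W,\Theta+sM)$ with log discrepancies $a(E)-\operatorname{ord}_EG$, such that*
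$$K_W+\Theta+sM_W\sim_{\mathbb Q}P+G,\qquad -K_W\text{ is big over }V,$$
*and $\operatorname{mult}_E\Theta\ge s\,b(E)$ for every $E$ on $W$.*

To prove this, take a log resolution of all the data that dominates $Y$ and $X$, and let $Y'$ be its part over $V$. All but finitely many divisors on $Y'$ have $\nu(E)=\operatorname{ord}_EG=0$. So by (ii) we may choose $Y'$ to contain an admissible divisor over every prime divisor of $V$. On $Y'$ put
$$\Theta'=\sum\big(1-a(E)+\operatorname{ord}_EG\big)E.$$
Then $K_{Y'}+\Theta'+sM\sim_{\mathbb Q}P+G$. The coefficients of $\Theta'$ are less than $1$, and $E$ is admissible exactly when its coefficient is at least $s\,b(E)$.

Let $R\ge0$ have as its support exactly the inadmissible divisors and the horizontal divisors that are exceptional over $X$. Choose its coefficients so that $\Theta'+R$ has coefficients in $[0,1)$. Over $V$ we have $K_{Y'}+\Theta'+R+sM\sim_{\mathbb Q}R$. Since $M$ is semiample and big, (Q1) gives a minimal model $W$ over $V$, and $R_W$ is semiample over $V$.

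The direct image of $\mathcal O(mR)$ on $V$ is $\mathcal O_V$ for every sufficiently divisible $m$. Indeed, a local section has no poles on the generic fibre of $X\to B$, so it lies in $k(B)$. It has no pole along a prime divisor of $V$, because some divisor above that one is not in $R$.

The minimal model has the same sections. So $\mathcal O(mR_W)$ is generated by its tautological section, which forces $R_W=0$. Thus every divisor on $W$ is admissible.

Let $\Theta$ be the pushforward of $\Theta'$. Both $K_{Y'}+\Theta'+sM$ and $K_W+\Theta+sM_W$ are pulled back from $V$, up to the same principal $\mathbb Q$-divisor. So they have the same log discrepancies. Finally, $-K_W\sim_{\mathbb Q}\Theta+sM_W$ over $V$, and this is big over $V$. The Claim follows.

**Step 3. A boundary for the base.** Let $\tau$ be as in (Q5), and let $\epsilon_1=\epsilon_1(d,\epsilon)$ be as in (Q4), taken rational and at most $\frac12$. We show that each prime divisor $\Gamma$ on any model of $k(B)$ has a rational number $g(\Gamma)\ge0$ such that:

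- (a) $\nu(E)\le m_E\,g(\Gamma)$ for some $E$ over $\Gamma$;
- (b) $\nu(E)\ge m_E\,g(\Gamma)$ for every $E$ on $Y$ over $\Gamma$;
- (c) $\epsilon_1\le\tau(\Gamma)-g(\Gamma)\le1$.

Choose a smooth model $V_0\to B$ that contains $\Gamma$. Choose a smooth model $Y_\Gamma$ dominating $Y$, $X$ and $V_0$, on which $\Delta$, the preimage of $\Gamma$, and the exceptional divisors over $X$ have simple normal crossings. Put
$$g=g(\Gamma)=\max\Big\{0,\ \min_E\nu(E)/m_E\Big\},$$
where $E$ runs over the divisors on $Y_\Gamma$ lying over $\Gamma$.

Property (a) is clear, and (b) holds because $\nu\ge0$ on $Y$. A minimizing $E$ gives
$$g\ge(a(E)-1)/m_E\ge\tau(\Gamma)-1,$$
which is the upper bound in (c).

For the lower bound, take $G=g\Gamma$. Shrink $V_0$ to a neighbourhood $V$ of the generic point of $\Gamma$ with two properties: every component of the preimage of $\Gamma$ in $Y_\Gamma$ dominates $\Gamma$, and every other prime divisor of $V$ is a divisor on $B$. Condition (ii) holds at $\Gamma$ by (a). It holds elsewhere because a divisor of $X$ lies over each divisor of $B$.

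For $E$ on $Y_\Gamma$ over $\Gamma$, we have $a(E)-m_Eg\ge\epsilon$. This is clear if $g=0$. Otherwise
$$a(E)-m_Eg\ge a(E)-\nu(E)=1-s\,b(E)\ge\epsilon.$$
So (i), with $\xi=\epsilon$, holds for the divisors of a log resolution over $V$, and therefore for all divisors.

Apply the Claim and pass to an ordinary pair. We get an $\epsilon$-lc Fano type fibration whose log canonical threshold over $\Gamma$ is at most $\tau(\Gamma)-g$. Now (Q4) gives (c).

Note also that (b) forces $g(\Gamma)=0$ when $\Gamma$ is on $B$.

**Step 4. Induction on the base.** Choose a smooth $B'\to B$ that is adapted to $\mathcal C$ and on which the formula of (Q5) holds with $M'$ nef. We also require the exceptional divisors and the support of $\sum(1-\tau(\Gamma))\Gamma$ to have simple normal crossings together. On $B'$ put
$$G_0=\sum g(\Gamma)\Gamma,\qquad \Delta'=\sum\big(1-\tau(\Gamma)+g(\Gamma)\big)\Gamma.$$
By (c), $\Delta'$ has coefficients in $[0,1-\epsilon_1]$. The divisor $K_{B'}+\Delta'+M'=P+G_0$ is psef.

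Let $\gamma\in\mathcal C$, and work on a common resolution. Both $Y$ and $B'$ are adapted to $\gamma$. So any divisor met by $\gamma$ is on $Y$, and is either horizontal or lies over a divisor of $B'$. By (b), $G_0\cdot\gamma\le N\cdot\gamma$. Then (4.2) gives
$$(K_{B'}+\Delta'+M')\cdot\gamma\le(K_Y+s(\Delta+M))\cdot\gamma<\delta.$$
The curves induced on $B'$ are negative, and their field of constants is $k$.

Require $\delta\le\delta(d-1,\epsilon_1)$. By induction we get an $\epsilon_2$-lc generalized pair $(V,\Theta_V+M')$ and a very ample $A_V$ with $A_V^{\dim V}\le r_2$, such that $A_V-Q$ is ample for $Q=K_V+\Theta_V+M'_V$. The constants $\epsilon_2$ and $r_2$ depend only on $d$ and $\epsilon$.

Let $a_V$ denote the log discrepancies of this pair, and put $G=Q-P$. Then
$$\operatorname{ord}_\Gamma G=\tau(\Gamma)-a_V(\Gamma)\quad\text{for every }\Gamma.$$
We check the hypotheses of the Claim.

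If $E$ lies over $\Gamma$, then $a(E)-\operatorname{ord}_EG\ge m_Ea_V(\Gamma)\ge\epsilon_2$. If $E$ is horizontal, this number is $a(E)\ge\epsilon$. So (i) holds with $\xi=\min(\epsilon,\epsilon_2)$.

If $\Gamma$ is on $V$, then $a_V(\Gamma)\le\tau(\Gamma)-g(\Gamma)$. When $\Gamma$ is on $B'$, this is the inequality $\operatorname{mult}_\Gamma\Theta_V\ge\operatorname{mult}_\Gamma\Delta'$. Otherwise $a_V(\Gamma)\le\epsilon_1$, and we use (c). Hence $\operatorname{ord}_\Gamma G\ge g(\Gamma)$, and (a) gives (ii).

The Claim now provides $(W,\Theta+sM)\to V$.

**Step 5. Removing the factor $s$.** Pass from $(W,\Theta+sM)$ to an ordinary $\xi$-lc pair $(W,\Lambda)$, so that $K_W+\Lambda\sim_{\mathbb Q}Q$. (If $V$ is a point, $Q=A_V=0$.) Let $c$ and $A_0$ be given by (Q3). Their bounds depend only on $d$ and $\epsilon$, so we may require $\delta\le c$.

By (4.1), $1/s=1+u$ with $0\le u\le c$. Since $(W,(1+2c)\Lambda)$ is klt, the pair $(W,\Lambda/s)$ is $\xi/2$-lc. So $(W,\Theta/s+M)$ is $\xi/2$-lc, and its boundary has coefficients at least $b$.

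Put $A=3dA_0+2A_V$. It is very ample. Its volume is bounded, by the Khovanskii–Teissier inequality, because $A\cdot A_0^{\dim W-1}$ is bounded. Finally,
$$A-(K_W+\Lambda/s)\sim_{\mathbb Q}(1+u)(A_V-Q)+(1-u)A_V+u(K_W+2dA_0)+(3-2u)dA_0 .$$
This is ample, since $K_W+2dA_0$ is nef by the cone theorem. So $(W,\Theta/s+M)$ and $A$ have the required properties. ∎

Let $\delta_d=\delta(d,\frac12)$. For a semiample and big $D$ on a model of a $d$-dimensional field $F$, define
$$L(D)=\operatorname{Const}\{\gamma\text{ negative}:(K+D)\cdot\gamma<\delta_d\}.$$
Clearly $L(D)\subset L(D')$ whenever $D'-D$ is nef.

**Corollary 4.2.** *There is an integer $\rho_d$ with the following property. If $K+D$ is big and $L(D)=k$, then all divisors of $S(D)$ lie on one $\mathbb Q$-factorial model of Picard number at most $\rho_d$.*

*Proof.* Choose finitely many of the curves defining $L(D)$ whose field of constants is $k$. Choose a smooth model $Y$ that is adapted to them and carries $D$. Proposition 4.1, with $\Delta=0$ and $M=D$, gives a pair $(W,\Theta+D)$.

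Suppose that $E$ is exceptional over $W$ and has log discrepancy greater than $1$ for this pair. The same is then true for the pair $(W,0+D)$, whose log discrepancies we denote by $a_0$. On a resolution $\mu:Y'\to W$ that dominates $Y$ and contains $E$, every effective $G\sim_{\mathbb Q}K_{Y'}+D$ has the form
$$G=\mu^*\mu_*G+\sum(a_0(E')-1)E'.$$
So $G$ contains $E$, and $E\notin S(D)$ by (2.1).

Thus the finitely many members of $S(D)$ that are not on $W$ have log discrepancy at most $1$. Pass to an ordinary pair and extract them by (Q1). The resulting morphism $\widetilde W\to W$, with its crepant boundary, satisfies the hypotheses of (Q3). This bounds the Picard number of $\widetilde W$. ∎

## 5. An invariant fibration or a stable model

**Theorem 5.1.** *For each $d\ge1$ there is $\eta_d>0$ with the following property. Let $\sigma$ be a twisted automorphism of an RC function field $F/k$ of dimension $d$, with $\lambda(F/k)<1+\eta_d$. Then at least one of the following holds.*

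*(I) There is a $\sigma$-invariant closed subfield $k\subsetneq L\subsetneq F$ such that $F/L$ and $L/k$ are RC.*

*(II) There is a $\sigma$-stable model $Z$ such that $Z_{\bar k}$ has a small $\mathbb Q$-factorialization of Picard number at most $\rho_d$.*

*Proof.* Write $\rho=\rho_d$ and $J=\rho+d$. Choose a rational $q\in(0,1)$, and then $\eta_d>0$, such that
$$q^{-J}<1+\delta_d/C_d,\qquad q(1+\eta_d)^d<1.$$
Let $H$ be ample on a model over $k$. Extend $\sigma$ to $\bar F=F\otimes_k\bar k$, and work in $\bar F$. Put
$$D_m=\sum_{|i|\le m}q^{|i|}\sigma^iH.$$
These divisors are semiample, big and defined over $k$. Comparing coefficients shows that
$$D_{m+1}-D_m\quad\text{and}\quad q^{-1}D_{m+1}-\sigma^{\pm1}D_m\quad\text{are nef}.\tag{5.1}$$

The thresholds $\theta(D_m)$ decrease to a limit $\theta$. We claim that $\theta>0$. Fix a nonconstant negative curve $\gamma_0$, which exists by Lemma 3.1. By (D1) and the choice of $\eta_d$,
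$$D_m\cdot\gamma_0\lesssim\sum_{i\in\mathbb Z}q^{|i|}\deg\sigma^i<\infty .$$
Since $K\cdot\gamma_0\le-1$, we have $\theta(D_m)\ge1/(D_m\cdot\gamma_0)$. This proves the claim.

Choose a rational $t_0>\theta$ with $t_0q^{-J}<\theta(1+\delta_d/C_d)$, and put $t_j=t_0q^{-j}$ for $0\le j\le J$. Choose $m_0$ with $\theta(D_{m_0})<t_0$. From now on $m\ge m_0$, so that every $K+t_jD_m$ is big.

The curve that Lemma 3.1 attaches to $D_m$ satisfies
$$(K+t_jD_m)\cdot\gamma=\Big(\frac{t_j}{\theta(D_m)}-1\Big)(-K\cdot\gamma)<\delta_d .$$
Hence $L(t_jD_m)\ne\bar F$. These closed subfields increase with $m$, so for large $m$ they equal a fixed closed subfield $L_j\neq\bar F$. The construction of $L(D)$ commutes with twisted automorphisms. So (5.1) gives
$$L_j\subset L_{j+1},\qquad\sigma^{\pm1}L_j\subset L_{j+1}.$$

*Case 1: $L_\rho\ne\bar k$.* The fields $L_\rho\subset\dots\subset L_{\rho+d}$ have transcendence degrees between $1$ and $d-1$. So $L_j=L_{j+1}$ for some $j\ge\rho$, and this field is $\sigma$-invariant. By Lemma 3.2, $\bar F/L_j$ is RC. The field $L_j/\bar k$ is RC because it is dominated by an RC variety.

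The group $\operatorname{Gal}(\bar k/k)$ acts by twisted automorphisms that fix every $D_m$, so it preserves $L_j$. By Galois descent, $L_j=L\otimes_k\bar k$ with $L=L_j\cap F$. This $L$ satisfies (I).

*Case 2: $L_\rho=\bar k$.* Then $L(t_\rho D_m)=\bar k$ for every $m$. By Corollary 4.2, the set $S(t_\rho D_m)$ lies on a $\mathbb Q$-factorial model $\widetilde W_m$ of Picard number at most $\rho$.

Since $S(t_0D_{m_0})\subset S(t_\rho D_m)$, the map $\widetilde W_m\dashrightarrow Z(t_0D_{m_0})$ is a birational contraction. By the negativity lemma its exceptional divisors are numerically independent, and their span contains no ample class. Therefore
$$\#\big(S(t_\rho D_m)\setminus S(t_0D_{m_0})\big)\le\rho-1\qquad\text{for all }m.$$

For $j\le\rho$, the increasing sets $S(t_jD_m)$ thus equal a fixed set $S_j$ for large $m$, and $\#(S_\rho\setminus S_0)\le\rho-1$. So $S_j=S_{j+1}$ for some $j<\rho$. By (5.1), $\sigma^{\pm1}S_j\subset S_{j+1}=S_j$.

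For large $m$, the model $Z(t_jD_m)$ is therefore $\sigma$-stable. It is defined over $k$, because its graded ring is. It has a small $\mathbb Q$-factorialization by (Q1). That model is a birational contraction of $\widetilde W_m$, so its Picard number is at most $\rho$. This is (II). ∎

## 6. Proofs of Theorems A, B and C(2)

**Lemma 6.1.** *For each $\rho$ there is $\kappa_\rho>0$ with the following property. Let $Z$ be a $\sigma$-stable model of $F/k$, and suppose that $Z_{\bar k}$ has a small $\mathbb Q$-factorialization $Z'$ of Picard number at most $\rho$. If $\lambda(F/k)<1+\kappa_\rho$, then $\deg\sigma^n\asymp n^{2e}$ for an integer $e\ge0$.*

*If moreover $e=0$ and $F/k$ is RC, then $F=k(u)$ for a point $u\in\mathbb P^N(F)$ with $k$-linearly independent coordinates, and $\sigma u=\mathsf Mu$ for some $\mathsf M\in\mathrm{PGL}_{N+1}(k)$.*

*Proof.* An extension of $\sigma$ to $F\otimes_k\bar k$ permutes the prime divisors of $Z'$. So it acts linearly on $N^1(Z')_{\mathbb R}$, preserving the psef cone and the lattice spanned by Weil divisors. For $A$ ample on $Z'$, the degree computed with $A$ is $\sigma^n[A]\cdot A^{d-1}$. This is comparable to $\|\sigma^n\|$, because $[A]$ is interior to the psef cone and $A^{d-1}$ is positive on its nonzero elements. Thus $\lambda(F/k)$ is the spectral radius of an integer matrix of size at most $\rho$.

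Only finitely many monic integer polynomials of degree at most $\rho$ have all their roots in $|z|\le2$. So for small $\kappa_\rho$ the spectral radius must be $1$. By Kronecker's theorem, some power $\sigma^p$ is then unipotent. The function $n\mapsto\sigma^{pn}[A]\cdot A^{d-1}$ is a polynomial that is positive on all of $\mathbb Z$, so it has even degree $2e$.

If $e=0$, then $\sigma^p$ acts trivially on $N^1(Z')$. If $F/k$ is RC, numerical and $\mathbb Q$-linear equivalence agree on $Z'$. Take an effective very ample $H$ on $Z$, and form the Weil divisor $H'=\sum_{0\le i<p}\sigma^iH$ on $Z$. Then $\sigma H'\sim_{\mathbb Q}H'$ over $\bar k$, and hence over $k$. After replacing $H$ by a multiple, we have $\sigma H'=H'+\operatorname{div}\varphi$ for some $\varphi\in F$.

The space $U=H^0(Z,H')\subset F$ then satisfies $\sigma U=\varphi^{-1}U$. It contains $H^0(Z,H)$, so ratios of its elements generate $F$. A basis of $U$ gives the point $u$. ∎

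The next lemma is well known.

**Lemma 6.2.** *A non-uniruled function field over $\mathbb C$ has a $\mathbb Q$-factorial model that is stable under all birational self-maps.*

*Proof.* On a smooth model $Y$, the divisor $K_Y$ is psef [BDPP]. Let $S$ be the set of prime divisors on $Y$ outside the negative part of its divisorial Zariski decomposition [Na, Chapter III]. On a higher smooth model, the support of the negative part consists of the strict transform of the old support and all the exceptional divisors. So $S$ does not depend on $Y$, and it is invariant under birational self-maps.

The negative part has finitely many components. Hence (2.1) gives $S(\beta A)=S$ for $A$ ample and small rational $\beta>0$. Take a small $\mathbb Q$-factorialization of $Z(\beta A)$. ∎

**Proof of Theorems A and B.** Let $F=\mathbb C(X)$, and let $F'$ be the function field of the base of the maximal RC fibration. It is invariant under all birational self-maps, $F/F'$ is RC, and $F'$ is either $\mathbb C$ or non-uniruled [GHS]. Let $\rho'$ be the Picard number of the model of $F'$ given by Lemma 6.2, with $\rho'=0$ if $X$ is RC. Put $\rho=\max(\rho',\rho_1,\dots,\rho_d)$ and
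$$\eta=\min\{\eta_1,\dots,\eta_d,\ \kappa_\rho,\ 2^{1/d}-1\}.$$
If $X$ is RC, this depends only on $d$.

Suppose that $\lambda(f)<1+\eta$. By log-concavity of the dynamical degrees, the topological degree of $f$ is at most $\lambda(f)^d<2$. So $f$ is birational. Put $\sigma=f^*$.

Apply Theorem 5.1 to $F/F'$, if this extension is nontrivial. Whenever (I) occurs, apply the theorem again to both of the resulting extensions. This is allowed, since they are RC and have dynamical degree at most $\lambda(f)$ by (D3). Dimensions drop at each splitting, so the process ends.

Together with $F'/\mathbb C$, if it is nontrivial, we obtain a chain of invariant closed subfields
$$\mathbb C=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_r=F$$
in which every step has a stable model as in Lemma 6.1. That lemma gives degrees $\asymp n^{2e_i}$ on $F_i/F_{i-1}$. The product formula gives $\lambda(f)=1$. Both theorems follow, with $X_i$ a model of $F_i$. ∎

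**Proof of Theorem C(2).** The hypothesis gives $\lambda(f)=1$. By (D3), $n^{2e_i}\lesssim\deg f^n$, so every $e_i$ is $0$. Every step is RC, so the second part of Lemma 6.1 applies to each. ∎

## 7. Proof of Theorem C(1)

Assume that $\deg f^n$ is unbounded. We may assume that $\lambda(f)=1$ and that every $e_i$ is $0$, since otherwise $\deg f^n\gtrsim n^2$.

Let $i$ be minimal such that the degrees on $F_i/\mathbb C$ are unbounded, and put $L=F_{i-1}$. Then $i\ge2$, so $F_i/L$ is RC. By Lemma 6.1, $F_i=L(u)$ with $u\in\mathbb P^N(F_i)$, and
$$\sigma^nu=\mathsf M_nu,\qquad \mathsf M_n=\sigma^{n-1}(\mathsf M)\cdots\sigma(\mathsf M)\,\mathsf M\in\mathrm{PGL}_{N+1}(L).$$
By (D3), it suffices to show that the degrees on $F_i/\mathbb C$ are $\asymp n$. We may replace $\sigma$ by a power. All heights below are over $\mathbb C$, and a matrix is regarded as a projective point.

**Degrees are comparable to $1+h(\mathsf M_n)$.** By (D2), the degree on $F_i$ is comparable to $h(\mathsf M_nu)$, which is $\lesssim1+h(\mathsf M_n)$.

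For the converse, take $N+2$ independent copies $u^{(j)}$ of $u$ over $L$. They form a projective frame, because the locus of $u$ over $L$ is geometrically irreducible and lies in no hyperplane. By Cramer's rule, $\mathsf M_n$ is given by multihomogeneous polynomials of fixed degrees in the points $u^{(j)}$ and $\mathsf M_nu^{(j)}$. Applying (D3) in the compositum of the copies gives $h(\mathsf M_n)\lesssim1+h(\mathsf M_nu)$.

It remains to prove that $h(\mathsf M_n)$ is bounded or $\asymp n$.

**A local formula.** The degrees on $L/\mathbb C$ are bounded. By Weil's regularization theorem (see [Ca, §2]), $L$ has a model $B$ on which $\sigma$ is an automorphism. A power of $\sigma$ fixes the numerical class of an ample divisor. We may therefore assume that the degree $\deg\Gamma$ of prime divisors on $B$ is $\sigma$-invariant.

For an invertible matrix $\mathsf A$ over $L$, put
$$\ell_\Gamma(\mathsf A)=\operatorname{ord}_\Gamma\det\mathsf A-(N+1)\min_{a,b}\operatorname{ord}_\Gamma\mathsf A_{ab}\ \ge0 .$$
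This function is bi-invariant under $\mathrm{PGL}_{N+1}(\mathcal O_\Gamma)$, and it vanishes exactly on that subgroup. Principal divisors have degree zero, so
$$(N+1)\,h(\mathsf M_n)=\sum_\Gamma\ell_\Gamma(\mathsf M_n)\deg\Gamma .$$
Only finitely many $\sigma$-orbits contribute, namely those containing a $\Gamma$ with $\ell_\Gamma(\mathsf M)>0$. We treat them one at a time.

**Infinite orbits.** Suppose that $\Gamma$ has an infinite orbit. There is $I$ such that $\sigma^a(\mathsf M)\in\mathrm{PGL}_{N+1}(\mathcal O_\Gamma)$ for $|a|>I$. We have
$$\ell_{\sigma^j\Gamma}(\mathsf M_n)=\ell_\Gamma\big(\sigma^{n-1-j}(\mathsf M)\cdots\sigma^{-j}(\mathsf M)\big).$$
By bi-invariance, this depends only on the intersection of the interval $[-j,n-1-j]$ with $[-I,I]$. It is zero when the intersection is empty. It equals a constant $c_\Gamma\ge0$ for the $n-O(1)$ values of $j$ where the intersection is all of $[-I,I]$. It is bounded for the remaining $O(1)$ values. So the orbit contributes $c_\Gamma n\deg\Gamma+O(1)$.

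**Finite orbits.** After passing to a power, we may assume that $\sigma\Gamma=\Gamma$. The semilinear map $T(v)=\mathsf M^{-1}\sigma(v)$ acts by a simplicial isometry on the Euclidean building of $\mathcal O_\Gamma$-lattices in $L^{N+1}$. For the standard vertex $o$ we have $T^no=\mathsf M_n^{-1}o$. By the theory of elementary divisors,
$$\operatorname{dist}(o,T^no)\asymp\ell_\Gamma(\mathsf M_n).$$
The building is a CAT(0) complex with finitely many shapes of cells. By Bridson's theorem [Br], every simplicial isometry of such a complex has a fixed point or translates along an axis. So $\ell_\Gamma(\mathsf M_n)$ is bounded or $\asymp n$.

Each of the finitely many contributions is nonnegative, and is bounded or $\asymp n$. The same therefore holds for $h(\mathsf M_n)$. Since it is unbounded, it is $\asymp n$. ∎
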